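# Information and analytic models of zero entropy transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is an ergodic, volume preserving $C^\infty$ diffeomorphism which is not a factor of any real-analytic diffeomorphism of a closed manifold with an absolutely continuous invariant measure. We also construct, for each $d$, an ergodic real-analytic diffeomorphism in dimension $d+5$ which is not a factor of any such analytic system in dimension at most $d$. Both results hold for infinite invariant measures too, in one more dimension. The examples have zero entropy and are variants of the skew product used by Aaronson and Park to obtain information of order $\sqrt n$. Lastly, we show that their skew product has entropy dimension exactly $\frac12$.

## §0 Introduction

Let $T$ be an invertible, conservative, ergodic transformation preserving a finite or infinite measure $m$ on $X$.

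Call $(M,\mu,F)$ a *smooth system* if $F$ is a $C^\infty$ diffeomorphism of a closed manifold $M$ and $\mu$ is a $\sigma$-finite invariant measure, absolutely continuous with respect to volume. The system is

- *analytic* if $M$ and $F$ are real-analytic;
- a *cover* of $T$ if there is a measurable $\pi:M\to X$ with $\pi\circ F=T\circ\pi$ and $\mu\circ\pi^{-1}=m$;
- a *model* of $T$ if, in addition, $\pi$ is invertible mod $0$.

When $m(X)<\infty$, a smooth cover forces the entropy to be finite ([Ku]). Zero entropy does not guarantee a model preserving a smooth positive volume ([O]). Many exotic transformations do have smooth, or even analytic, models ([AK], [FK]). This leaves two questions about transformations which have a smooth model. Can the model be made analytic? Can its dimension be bounded? The dimensional obstructions we know of concern circles and surfaces: for example, by [Pe], the K-automorphism of [Ka] has no model on a surface.

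When $m(X)=\infty$, $T$ has a two-set generator whatever its entropy ([K2]). If singular measures were allowed, a single analytic horseshoe would therefore model every such $T$. We know of no earlier obstruction in the absolutely continuous case. The slow entropy obstructions of [KT] and [H] concern actions of $\mathbb Z^2$.

We answer both questions negatively in the analytic category, for finite and for infinite measure. Entropy is understood in Krengel's sense ([K1]).

**Theorem A.** *There is an ergodic, zero entropy $C^\infty$ diffeomorphism of a closed $5$-manifold, preserving a smooth volume, which has no analytic cover in any dimension.*

*There is also a conservative, ergodic, zero entropy $C^\infty$ diffeomorphism of a closed $6$-manifold, preserving an infinite measure equivalent to volume, which has no analytic cover.*

Here "analytic" can be replaced by "Gevrey", or by any prescribed growth of derivatives (see §2 and §5).

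**Theorem B.** *For each $d\ge1$ there is an ergodic, zero entropy, real-analytic diffeomorphism of a closed $(d+5)$-manifold, preserving an analytic volume, which has no analytic cover of dimension at most $d$.*

*The same holds in dimension $d+6$ for a conservative, ergodic, zero entropy, real-analytic diffeomorphism preserving an infinite measure equivalent to volume.*

The examples start from [AP, §7], where a Bernoulli flow is driven by a cocycle over a rotation. That skew product has zero entropy, but its information grows like $\sqrt n$, as for Boole's transformation. It is shown there that its entropy dimension, in the sense of [FP], is at most $\frac12$. The lower bound is left open, for want of a local time theorem. No such theorem is needed.

**Theorem C.** *The transformation of [AP, §7] has entropy dimension $\frac12$. The lower bound uses only the central limit theorem for the cocycle.*

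Entropy dimension counts names of length $n$. To prove Theorems A and B we count the possible *laws* of these names instead (§1). An analytic system of dimension $d$ can be simulated for $n$ steps from $O(n^{d+1})$ bits of data (§2).

Our skew products have a geodesic flow in the fibre, and a horocyclic term is added to the cocycle (§3). The geodesic flow makes exponentially small horocyclic terms visible. A large random table can thus be stored in a very small perturbation (§4). Theorems A and B follow in §5, and Theorem C is proved in §6.

Separating function classes by their metric entropy is the method of Vitushkin and Kolmogorov ([Vi], [KTi]). Approximation by conjugates of rotations is from [AK], in the category form of [FH]. Analytic affine cocycles acting on a unit tangent bundle appear, for another purpose, in [GB]. The summation over scales in §6 is modelled on the local entropy averages of [HS]. For the complexity of related skew products see [A2] and [CV].

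## §1 Names and their laws

Fix a Euclidean space $V$.

- An *$n$-name* is a vector $v=(v_0,\dots,v_{n-1})\in V^n$, with norm $\|v\|:=\sum_t|v_t|$.

In infinite measure, errors must be compared with the number of visits to a set of finite measure, rather than with $n$. Accordingly, set
$$\operatorname{dist}(v,v'):=\frac{\|v-v'\|}{2+\|v\|+\|v'\|+\|v-v'\|}.$$
This is a metric bounded by $\frac12$. It is the Steinhaus transform ([DD]) of the norm distance, with respect to an added point at distance $1+\|v\|$ from each $v$. Evidently
$$\operatorname{dist}(v,v')\le\frac{\|v-v'\|}{2+\|v\|},\qquad \operatorname{dist}(v,v')\le\epsilon\le\tfrac16\ \Longrightarrow\ \|v-v'\|\le3\epsilon(1+\|v\|).\tag{1}$$

- The distance $\bar d$ between two probabilities on $V^n$ is the infimum of the mean of $\operatorname{dist}$ over their couplings.
- An *observable* is a bounded measurable $\varphi:X\to V$ with $\int|\varphi|\,dm=1$.
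- $\mathcal L_n(T,\varphi)$ is the law of $(\varphi\circ T^t)_{0\le t<n}$ under the probability $|\varphi|\,m$.

## §2 Simulation of smooth systems

### Regularity classes

Let $\mathbf A=(A_r)_{r\ge0}$ be a sequence of positive numbers. Let $F$ be a diffeomorphism of a closed $d$-manifold $M\subset\mathbb R^E$, and let $J>0$ be its Jacobian for the induced volume.

Say that $F$ is *of class $\mathbf A$, with constant $\Lambda$,* if

- $M$ is covered by the images of finitely many smooth embeddings $\kappa_i:[0,1]^d\to M$, $1\le i\le I$;
- each coordinate $g$ of $\kappa_i$, $F\circ\kappa_i$ and $(\log J)\circ\kappa_i$ satisfies $|\partial^\beta g|\le\Lambda^{|\beta|+1}A_{|\beta|}$ for all $\beta$;
- $F$ and $\log J$ are $\Lambda$-Lipschitz on $M$ for the Euclidean distance.

The last condition can always be met by increasing $\Lambda$. A closed analytic manifold embeds analytically in some $\mathbb R^E$ ([M]), so analytic systems are of class $(r!)$. Gevrey diffeomorphisms of analytic manifolds are all of class $(e^{r^2})$.

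### Simulators

Fix $\mathbf A$. A *type* $\mathfrak t$ consists of

- positive integers $d,E,I,\Lambda$;
- a polynomial $\psi:\mathbb R^E\to V$ with rational coefficients;
- rational-valued dyadic step functions $\varrho_i\ge0$ and $\ell_i$ on $[0,1]^d$, for $1\le i\le I$, with $\sum_i\int\varrho_i=1$.

There are countably many types. A *simulator* of type $\mathfrak t$ is a diffeomorphism of class $\mathbf A$, together with its maps $\kappa_i$, having the constants $d,E,I,\Lambda$.

To run it, choose $(i,s)$ with density $\varrho_i(s)$, put $p=\kappa_i(s)$, and output
$$Y_t:=\psi(F^tp)\,\sigma\Big(\ell_i(s)-\sum_{j<t}\log J(F^jp)\Big).$$
Here $\sigma=1$ on $(-\infty,0]$, $\sigma=0$ on $[1,\infty)$, and $\sigma$ is linear in between. This cutoff is needed because an infinite invariant density may be nowhere locally integrable.

Let $\mathfrak S_n(\mathfrak t)$ be the set of laws of $(Y_t)_{t<n}$, over all simulators of type $\mathfrak t$.

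**Proposition 2.1.** *For each type $\mathfrak t$ and $\epsilon>0$, the set $\mathfrak S_n(\mathfrak t)$ is covered by $\exp(e^{o(n)})$ balls of $\bar d$-radius $\epsilon$. If $A_r=r!$, then $\exp(O(n^{d+1}))$ balls suffice.*

*Proof.* Take two simulators whose functions $\kappa_i$, $F\kappa_i$, $(\log J)\kappa_i$ differ uniformly by at most $\delta$. Run both from the same $(i,s)$, and put $e_t:=|F^tp-\tilde F^t\tilde p|$, so that $e_0\le\delta$.

Writing $F^tp=\kappa_j(s')$, we have $|\tilde\kappa_j(s')-\tilde F^t\tilde p|\le e_t+\delta$. Hence both $e_{t+1}$ and $|\log J(F^tp)-\log\tilde J(\tilde F^t\tilde p)|$ are at most $\delta+\Lambda(e_t+\delta)$. All manifolds of type $\mathfrak t$ lie in one ball, on which $\psi$ is bounded and Lipschitz. Thus
$$\|Y-\tilde Y\|\le e^{Cn}\delta,\qquad C=C(\mathfrak t).$$

It remains to count the data to accuracy $\delta=\epsilon e^{-Cn}$. This is the classical count of [KTi].

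For fixed $r$, use Taylor polynomials of degree $r-1$ on cubes of side comparable to $\delta^{1/r}$, and round their coefficients. This takes $O(\delta^{-d/r}\log\frac1\delta)$ bits. Since $r$ is arbitrary, the first assertion follows.

If $A_r=r!$, use cubes of side $1/(2\Lambda d)$, on which the remainder of order $r$ is at most $\Lambda2^{-r}$. Take $r=O(\log\frac1\delta)$. There are $O(r^d)$ coefficients, each needing $O(\log\frac1\delta)$ bits. This gives the second assertion. $\square$

**Proposition 2.2.** *Suppose that $T$ has a $d$-dimensional cover of class $\mathbf A$. For each observable $\varphi$ and $\epsilon>0$ there is a type $\mathfrak t$ of dimension $d$ such that*
$$\bar d\big(\mathcal L_n(T,\varphi),\mathfrak S_n(\mathfrak t)\big)<\epsilon\quad\text{for all } n\ge1.$$

*Proof.* Write $\mu=h\cdot\mathrm{vol}$. Put $g:=\varphi\circ\pi$ on $[h>0]$ and $g:=0$ elsewhere. Under $\tilde P:=|g|\mu$, the name $(g\circ F^t)_{t<n}$ has law $\mathcal L_n(T,\varphi)$. By invariance of $\mu$,
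$$\log h(F^tp)=\log h(p)-\sum_{j<t}\log J(F^jp)\qquad\mu\text{-a.e.}\tag2$$

Fix $\delta>0$. Choose $c$, and then a rational polynomial $\psi$, so that
$$\int_{[h>e^c]}|g|\,d\mu<\delta,\qquad e^{c+3}\int_M|\psi-g|\,d\mathrm{vol}<\delta.$$
The function $\mathcal E:=1_{[h\le e^{c+3}]}|\psi-g|+1_{[h>e^c]}|g|$ then satisfies $\int\mathcal E\,d\mu<2\delta$.

Lift $\tilde P$ to an absolutely continuous probability on the disjoint union of the cubes. Choose $(\varrho_i)$ within $\delta$ of this lift in total variation. Choose $(\ell_i)$ so that
$$|\ell_i(s)-(\log h(\kappa_is)-c-1)|\le1$$
off a set of lifted probability $\delta$.

When this inequality holds, (2) shows that the cutoff at time $t$ equals $1$ if $h(F^tp)\le e^c$, and equals $0$ if $h(F^tp)\ge e^{c+3}$. Therefore
$$|Y_t-g(F^tp)|\le\mathcal E(F^tp)\qquad(t\ge0).$$
By Hopf's maximal ergodic theorem, applied to $\mathcal E-\sqrt\delta\,|g|$,
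$$\tilde P\Big(\exists n:\ \sum_{t<n}\mathcal E\circ F^t>\sqrt\delta\sum_{t<n}|g|\circ F^t\Big)\le2\sqrt\delta .$$
By (1), the true and simulated names can be coupled so that their distance is at most $\sqrt\delta$, off an event of probability at most $2\delta+2\sqrt\delta$. Take $\delta$ small. $\square$

## §3 A space of skew products

### The fibre

Let $N:=SL_2(\mathbb R)/\Gamma$, where $\Gamma$ is a cocompact lattice, and let $\nu$ be its invariant probability. Put
$$a(t):=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u(s):=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\text{so that}\quad a(t)u(s)a(-t)=u(e^ts).$$

By Furstenberg's theorem ([Fu]), the horocycle flow is uniquely ergodic. That is, for continuous $\chi$,
$$\frac1S\int_0^S\chi(u(s)y)\,ds\longrightarrow\int\chi\,d\nu\quad\text{uniformly in }y\in N\text{ as }S\to\infty.\tag3$$

Let $Z$ be either $\{0\}$ (the *finite case*) or $\mathbb R$ (the *infinite case*). The group $G:=\{a(t)u(s)\}\times Z$ acts on $N\times Z$, by translation in the second factor.

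### The cocycles

Fix $D\ge1$ and let $\mathbb T:=\mathbb R^{D+1}/\mathbb Z^{D+1}$, with coordinates $x_0,\dots,x_D$. Let $\mathcal F$ be one of the following Fréchet algebras of real functions on $\mathbb T$.

- The *smooth* algebra $C^\infty(\mathbb T)$, with norms $\|f\|_r:=\sum_{|\beta|\le r}\sup|\partial^\beta f|/\beta!$.
- The *entire* algebra of functions extending holomorphically to $\mathbb C^{D+1}$, with $\|f\|_r$ the supremum of $|f|$ over $\max_i|\operatorname{Im}x_i|\le r$.

These norms are submultiplicative and translation invariant. The maps $\mathbb T\to G$ whose coordinates $t,s,z$ lie in $\mathcal F$ form a completely metrizable topological group $\mathcal F(G)$.

Let $X:=\mathbb T\times N\times Z$, with the product measure $m$. For $\alpha\in\mathbb R^{D+1}$ and $c\in\mathcal F(G)$, define
$$T_{\alpha,c}(x,y,z):=(x+\alpha,\ c(x)(y,z)).$$
In the infinite case, translations of $\mathbb R$ extend to Möbius maps, so $T_{\alpha,c}$ extends to $\mathbb T\times N\times\mathbb{RP}^1$. Thus $(X,m,T_{\alpha,c})$ is a smooth system of dimension $D+4$ or $D+5$. It is analytic when $\mathcal F$ is the entire algebra.

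For $\gamma\in\mathcal F(G)$ put
$$H_\gamma(x,y,z):=(x,\gamma(x)(y,z)),\qquad T[\alpha,\gamma]:=H_\gamma\,T_{\alpha,1}\,H_\gamma^{-1}.$$
The cocycle of $T[\alpha,\gamma]$ is $\gamma(x+\alpha)\gamma(x)^{-1}$.

- Let $\mathcal O$ be the closure in $\mathbb R^{D+1}\times\mathcal F(G)$ of the set of all $T[\alpha,\gamma]$.

This is a Baire space. The periodic maps $T[\alpha,\gamma]$, with $\alpha$ rational, are dense in it.

**Proposition 3.1.** *The conservative, ergodic, zero entropy transformations are residual in $\mathcal O$.*

*Proof.* ¶1 *Ergodicity.* Let $\Psi$ be continuous and compactly supported, with $\int\Psi\,dm=0$, and let $\epsilon>0$. The set of $T\in\mathcal O$ with
$$\inf_n\Big\|\frac1n\sum_{t<n}\Psi\circ T^t\Big\|_1<\epsilon$$
is open. We show that it is dense.

Take $T[\alpha,\gamma]$ with $q\alpha\in\mathbb Z^{D+1}$, and let
$$\gamma_*(x):=\big(u(S'\cos2\pi jqx_1),\ S\cos2\pi jqx_0\big),$$
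where $j\in\mathbb N$, and $S=0$ in the finite case. Since $\gamma_*$ is $\alpha$-periodic, $T[\alpha',\gamma\gamma_*]\to T[\alpha,\gamma]$ as $\alpha'\to\alpha$. If $\alpha'$ is totally irrational, the above norms tend to the $L^1(N\times Z)$ norm of
$$(y,z)\mapsto\int_{\mathbb T}\Psi\circ H_\gamma\big(x,\gamma_*(x)(y,z)\big)\,dx.$$

Let $\bar\Psi:=\int\Psi\circ H_\gamma\,dx$, and let $\omega$ be the arcsine law on $[-1,1]$. As $j\to\infty$, this function tends in $L^1$ to
$$\iint\bar\Psi(u(S's')y,\ z+Ss)\,\omega(ds')\,\omega(ds).$$
As $S'\to\infty$, by (3) and absolute continuity of $\omega$, this tends to $\int\hat\Psi(z+Ss)\,\omega(ds)$, where $\hat\Psi:=\int\bar\Psi\,d\nu$.

In the finite case $\hat\Psi=0$. In the infinite case $\int\hat\Psi\,dz=0$, so its convolution with the dilated density of $\omega$ tends to $0$ in $L^1$ as $S\to\infty$. This proves density.

Intersect these open sets over rational $\epsilon$ and a countable family of $\Psi$ which is dense among the integrable functions of integral zero. For $T$ in the intersection, every bounded invariant function annihilates all such functions, and so is constant. An invertible, ergodic transformation of a non-atomic space is conservative ([A1, §1.2]).

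¶2 *Entropy.* Let $X_1:=[|z|\le1]$, let $\mathcal P$ be a finite partition of $X_1$ with null boundaries, and let $\epsilon>0$. If $T_0\in\mathcal O$ is periodic, so is its induced map on $X_1$. For some $n$, the $\mathcal P$-itinerary of the first $n$ visits to $X_1$ therefore has entropy less than $\epsilon n$.

This itinerary converges a.e. as $T\to T_0$. Hence $h(T_{X_1},\mathcal P)<\epsilon$ for every conservative $T$ near $T_0$. Now let $\epsilon\to0$, and let $\mathcal P$ run through an increasing generating sequence. $\square$

## §4 Perturbations which store a table

Embed $N$ smoothly in the unit sphere of a Euclidean space $V$. Let $w(z):=\max(0,1-|z|)$. In both the finite and the infinite case,
$$\varphi(x,y,z):=w(z)\,y$$
is an observable. The law $\mathcal L_n(T):=\mathcal L_n(T,\varphi)$ depends $\bar d$-continuously on $T\in\mathcal O$.

**Proposition 4.1.** *There is $\epsilon_0>0$ with the following property. For each non-empty open $\mathcal U\subset\mathcal O$, there are $c>0$ and infinitely many $n$ for which every cover of $\{\mathcal L_n(T):T\in\mathcal U\}$ by balls of $\bar d$-radius $\epsilon_0$ has at least*
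$$\exp(e^{cn})\ \ \text{members (smooth algebra)},\qquad \exp(cn^{D+1})\ \ \text{members (entire algebra)}.$$

*Proof.* For $v\in V$ let $\chi_v(y):=\max(0,1-|y-v|/\rho)$. Fix $\rho\in(0,1)$ so small that $\int\chi_v\,d\nu\le\frac1{100}$ for all $v$, and put $\epsilon_0:=\rho/2000$.

Choose $T[\alpha,\gamma]\in\mathcal U$ with $q\alpha\in\mathbb Z^{D+1}$ for some $q\in\mathbb N$. Write $\gamma=(g,\eta)$, where $\eta$ is the $Z$-component.

**¶1** *There is $\lambda\ge1$, depending only on $\gamma$, with the following property. Suppose that $\tau_0=0$ and that, for $1\le i\le Q$, we have $\tau_i\ge\tau_{i-1}+\lambda$, $w_i\in[0,1]$, and a function $\chi_i$ of the form $y\mapsto\chi_v(g(x)y)$. Then for all $y\in N$ and $e\in\mathbb Z$,*
$$\int_e^{e+1}\exp\Big(\sum_iw_i\,\chi_i(a(\tau_i)u(s)y)\Big)ds\le\exp\Big(\frac1{20}\sum_iw_i\Big).\tag4$$

The functions $y\mapsto\chi_v(g(x)y)$ are uniformly Lipschitz and have integrals at most $\frac1{100}$. So there is $\delta_0\in(0,1)$ such that each varies by at most $\frac1{100}$ along horocycle segments of length $\delta_0$. By (3) and the Arzelà–Ascoli theorem, there is $S_0$ such that each has average at most $\frac1{50}$ along every segment of length at least $S_0$. Choose $\lambda\ge1$ with $\delta_0e^\lambda\ge2S_0$.

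Let $\mathcal D_0$ be the trivial partition of $[e,e+1)$. For $i\ge1$, let $\mathcal D_i$ be the dyadic partition with mesh in $(\frac12\delta_0e^{-\tau_i},\delta_0e^{-\tau_i}]$. Put
$$f_i(s):=\chi_i(a(\tau_i)u(s)y)=\chi_i(u(e^{\tau_i}s)a(\tau_i)y),\qquad\bar f_i:=E(f_i\mid\mathcal D_i).$$
Then $f_i\le\bar f_i+\frac1{100}$ and $E(\bar f_i\mid\mathcal D_{i-1})\le\frac1{50}$. Since $\exp(s)\le1+2s$ on $[0,1]$,
$$E\big(\exp(w_i\bar f_i)\mid\mathcal D_{i-1}\big)\le\exp(w_i/25).$$
Successive conditioning gives (4).

**¶2** *Parameters and useful times.* Let $k\ge3$ be odd and let $B,Q\in\mathbb N$. We shall choose $k$, then $B$, and finally let $Q\to\infty$. Put
$$L:=4\lambda Q,\qquad n:=12kBQ,\qquad\alpha':=\alpha+\frac{\mathbf e_0}{qn},\qquad p(s):=\cos2\pi ks,$$
where $\mathbf e_0=(1,0,\dots,0)$.

For $x\in\mathbb T$ write $qx=(\xi_0,\xi)$, and call $\xi\in\mathbb R^D/\mathbb Z^D$ the *tag* of $x$. Along the orbit $x^t:=x+t\alpha'$ we have
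$$qx^t=(\xi_0+t/n,\ \xi),$$
so the tag is constant. Define
$$P:=w(z+\eta(x))\,m,\qquad w_t:=w(z+\eta(x^t)),\qquad W:=\sum_{t<n}w_t.$$
Then $P$ is a probability, under which the tag is uniformly distributed.

Call $t\in[0,n)$ *useful* if $\xi_0+t/n$ lies in one of the windows
$$I_j:=\Big[\frac jk-\frac1{6k},\ \frac jk-\frac1{12k}\Big)\pmod 1,\qquad 0\le j<k.$$
Let $U$ be the sum of $w_t$ over the useful times. We claim that there are $c_1>0$ and a set $A$ with $P(A)\ge\frac34$, both independent of $k,B,Q$, such that
$$W\ge c_1n,\qquad U\ge W/20\qquad\text{on }A,\tag5$$
provided that $k$ is large, and $n$ is large given $k$.

To see this, put
$$\bar w(s):=\frac1q\sum_{i<q}w\big(z+\eta(x+i\alpha+s\mathbf e_0/q)\big),\qquad\mathcal V(x,z):=\int_0^1\bar w(s)\,ds.$$
The functions $\bar w$ are uniformly Lipschitz. Also $\mathcal V>0$ $P$-a.e., because $\bar w(0)>0$ $P$-a.e. Choose $c_1$ so that $A:=[\mathcal V\ge2c_1]$ has $P(A)\ge\frac34$.

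Group the times into runs of length $q$. The windows form a $\frac1k$-periodic set of density $\frac1{12}$, so
$$W/n=\mathcal V+O(1/n),\qquad U/n=\mathcal V/12+O(1/k)+O(k/n),$$
with constants depending only on $\gamma$ and $q$. This proves (5).

Fix $k$ large enough for (5), and so that
$$\frac{c_1k}{16\lambda}\ge5(D+5)+2.\tag6$$
From now on, $C$ denotes constants independent of $Q$ and of the table chosen in ¶4.

**¶3** *There is a real, entire, $1$-periodic function $\theta$ with $\theta(0)=1$ and $\theta(j/k)=0$ for $0<j<k$, such that $e^{Lp}\theta'$ is a trigonometric polynomial of degree less than $k/2$ whose coefficients are at most $12e^{-L/2}$ in modulus.*

For $0<|l|<k/2$, the function $e^{-Lp(s)}e^{2\pi ils}$ has its Fourier spectrum in $l+k\mathbb Z$. It therefore has a periodic primitive $\theta_l$ of mean zero, and $\theta_l(s+1/k)=e^{2\pi il/k}\theta_l(s)$. Hence
$$2|\theta_l(0)|\ge|\theta_l(1/k)-\theta_l(0)|=\int_{-1/(2k)}^{1/(2k)}e^{L\cos2\pi ks}\cos(2\pi ls)\,ds\ge\frac{e^{L/2}}{6k}.$$
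For the last inequality, note that the integrand is positive, and is at least $\frac12e^{L/2}$ for $|s|\le\frac1{6k}$. Now take
$$\theta:=\frac1k\Big(1+\sum_{0<|l|<k/2}\frac{\theta_l}{\theta_l(0)}\Big).$$

**¶4** *The table and the perturbation.* By continuity of the group operations there are $r\ge1$ and $\delta_1\in(0,1)$ with the following property. An element of $\mathcal O$ with rotation vector $\alpha'$ and cocycle
$$\gamma(x+\alpha')\,a(f_1(x))\,u(f_2(x))\,\gamma(x)^{-1}$$
belongs to $\mathcal U$ whenever $|\alpha'-\alpha|$, $\|f_1\|_r$ and $\|f_2\|_r$ are less than $\delta_1$.

Let $\Delta:=\lfloor e^{c_2L}\rfloor$ for the smooth algebra and $\Delta:=\lfloor c_2L\rfloor$ for the entire algebra, where $c_2>0$ is chosen below. Let $K:=(2\Delta+1)^D$. The *table* is the random vector $\Phi=(\Phi_j)_{0\le j<k}$ of trigonometric polynomials
$$\Phi_j(\xi):=K^{-1/2}\sum_{l\in\mathbb Z^D,\ |l|_\infty\le\Delta}\zeta_{j,l}\,\big(\cos2\pi l\cdot\xi+\sin2\pi l\cdot\xi\big),$$
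with independent standard Gaussian coefficients $\zeta_{j,l}$. Write $\mathbb P,\mathbb E$ for probability and expectation over tables.

The covariance of $\Phi_j(\xi)$ and $\Phi_j(\xi')$ is $K^{-1}\sum_l\cos2\pi l\cdot(\xi-\xi')$. Consequently:

- on each translate of the $K$-point grid $\mathcal G:=\frac1{2\Delta+1}\mathbb Z^D/\mathbb Z^D$, the $kK$ values $\Phi_j(\xi)$ are independent standard Gaussians.

Call $\Phi$ *good* if $\sum|\zeta_{j,l}|\le2kK$. By Markov's inequality, $\mathbb P(\Phi\text{ is good})\ge\frac12$.

For good $\Phi$, consider $\Phi_j(\xi)$ as a function of $x$. Its norm $\|\cdot\|_r$ is at most $CK(1+\Delta)^r$ in the smooth algebra, and at most $CKe^{2\pi qrD\Delta}$ in the entire algebra. Fix $c_2$ so small that this is at most $e^{L/4}$ for large $Q$.

Define
$$\Theta(s,\xi):=\sum_{j<k}\theta(s-j/k)\,\Phi_j(\xi),\qquad\gamma_*(s,\xi):=a(Lp(s))\,u(\Theta(s,\xi)),$$
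$$T_\Phi:=T[\alpha',\ \gamma\cdot\gamma_*(q\,\cdot)].$$
Then $\Theta(j/k,\xi)=\Phi_j(\xi)$. By ¶3, for good $\Phi$ the function $b:=e^{Lp(s)}\partial_s\Theta$ satisfies
$$\|b(q\,\cdot)\|_r\le Ce^{-L/4}.\tag7$$

The cocycle of $T_\Phi$ has the form displayed above, with
$$f_1=L\big(p(\xi_0+\tfrac1n)-p(\xi_0)\big),\qquad f_2=\int_0^{1/n}e^{L(p(\xi_0)-p(\xi_0+s))}\,b(\xi_0+s,\xi)\,ds.$$
Since $L/n=\lambda/(3kB)$, we can fix $B$ so large that $\frac Ln\|p'(qx_0)\|_r<\delta_1$. Then $\|f_1\|_r<\delta_1$, and by (7), $\|f_2\|_r\to0$ as $Q\to\infty$. Also $\alpha'\to\alpha$.

Thus, for large $Q$, we have $T_\Phi\in\mathcal U$ for every good $\Phi$.

**¶5** *The names of $T_\Phi$.* Changing variables by the conjugacy, $\mathcal L_n(T_\Phi)$ is the law under $P$ of the name
$$v_t:=w_t\cdot g(x^t)\,\gamma_*(\xi_0+t/n,\ \xi)\,y,$$
which has norm $\|v\|=W$. Let $\Phi$ be good and $Q$ large.

(a) *There is a set $\mathcal N(\Phi)$ of at most $e^{5(D+5)L}$ names such that each name arising from the support of $P$ is within norm distance $1$ of $\mathcal N(\Phi)$.*

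Indeed, $|\theta|+|\theta'|\le Ce^{L/2}$, so $|\Theta|+|\nabla\Theta|\le Ce^{3L/4}$. The entries of $\gamma_*^{\pm1}$ and their first derivatives are therefore at most $e^{3L/2}$. The derivatives of $(x,y)\mapsto\gamma_*(qx)y$ are bounded by a constant times products of two such quantities. Hence $(x,y,z)\mapsto v$ is Lipschitz with constant $Cne^{3L}\le e^{4L}$. The support of $P$ is a fixed compact set of dimension at most $D+5$, and (a) follows.

Next, put $s_t:=\xi_0+t/n$, and let $j(t)/k$ be a point of $\frac1k\mathbb Z$ nearest to $s_t$. Indices are read mod $k$. Define the *simplified name*
$$\hat v_t:=w_t\,\hat y_t,\qquad\hat y_t:=g(x^t)\,a(Lp(s_t))\,u(\Phi_{j(t)}(\xi))\,y.$$
This is defined for every table, and involves the table only through the $k$ numbers $\Phi_j(\xi)$.

(b) *For good $\Phi$, $\|v-\hat v\|\le1$.*

We have $p(s)\ge p(s_t)$ for $s$ between $s_t$ and $j(t)/k$. Hence
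$$e^{Lp(s_t)}\,|\Theta(s_t,\xi)-\Phi_{j(t)}(\xi)|\le\sup|b|\le Ce^{-L/4}.$$
Thus $\gamma_*(s_t,\xi)$ differs from $a(Lp(s_t))u(\Phi_{j(t)}(\xi))$ by a left factor $u(s)$ with $|s|\le Ce^{-L/4}$. So $\|v-\hat v\|\le Cne^{-L/4}\le1$.

**¶6** *For each $(x,y,z)\in A$ and each name $v'$,*
$$\mathbb P\big(\|\hat v-v'\|\le\rho W/40\big)\le2^k\exp\Big(-\frac{c_1kL}{16\lambda}\Big).\tag8$$

Put $\chi^t:=\chi_{v'_t/w_t}(\hat y_t)$ if $w_t>0$, and $\chi^t:=0$ otherwise. Then $|\hat v_t-v'_t|\ge\rho w_t(1-\chi^t)$. By (5), the event in (8) implies
$$\Sigma:=\sum_{t\text{ useful}}w_t\chi^t\ge U/2 .$$

Each window $I_j$ contains exactly $BQ$ of the points $s_t$. Split these into $B$ progressions of step $B/n$ and length $Q$. On $I_j$ we have $p\ge\frac12$ and $p'\ge\pi k$. Along each progression, the numbers $Lp(s_t)$ therefore start above $\lambda$ and increase by at least $L\pi kB/n=\pi\lambda/3\ge\lambda$. So ¶1 applies to each progression, with $s=\Phi_j(\xi)$.

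Let $\Sigma_j$ and $U_j$ be the contributions of $I_j$ to $\Sigma$ and $U$. By (4) and Hölder's inequality, the integral of $\exp(\Sigma_j/B)$ over each interval $s\in[e,e+1]$ is at most $\exp(U_j/(20B))$.

The suprema of the standard Gaussian density over these unit intervals sum to less than $2$, and the $\Phi_j(\xi)$ are independent. Hence
$$\mathbb E\exp(\Sigma/B)\le2^k\exp\Big(\frac U{20B}\Big),\qquad\mathbb P(\Sigma\ge U/2)\le2^k\exp\Big(-\frac{9U}{20B}\Big).$$
By (5), $U/B\ge\frac35c_1kQ$. Since $Q=L/(4\lambda)$, this gives (8).

**¶7** *Conclusion.* Fix a good table $\Phi^0$ and let $\mathcal N:=\mathcal N(\Phi^0)$. For a random table $\Phi$, let $\mathcal Y_\Phi$ be the set of points of $A$ whose simplified name lies within norm distance $\rho W/40$ of $\mathcal N$.

Let $\Xi(\xi)\in[0,1]$ be the conditional $P$-probability of $\mathcal Y_\Phi$ given the tag $\xi$. By (a), (6) and (8), for large $Q$,
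$$\mathbb E\,\Xi(\xi)\le e^{-L},\qquad\text{whence}\qquad\mathbb E\,e^{L\,\Xi(\xi)}\le1+e^L\,\mathbb E\,\Xi(\xi)\le2.$$

The variable $\Xi(\xi)$ depends on $\Phi$ only through the numbers $\Phi_j(\xi)$. So the variables $\Xi(\xi+\xi')$, $\xi'\in\mathcal G$, are independent. Also
$$K\,P(\mathcal Y_\Phi)=\int\sum_{\xi'\in\mathcal G}\Xi(\xi+\xi')\,d\xi.$$
Jensen's inequality now gives $\mathbb E\exp(KL\,P(\mathcal Y_\Phi))\le2^K$, and so
$$\mathbb P\big(P(\mathcal Y_\Phi)\ge\tfrac12\big)\le2^Ke^{-KL/2}\le e^{-KL/4}.\tag9$$

Suppose that $\Phi$ is good and $\bar d(\mathcal L_n(T_\Phi),\mathcal L_n(T_{\Phi^0}))\le2\epsilon_0$. By Markov's inequality, on a set of $P$-probability at least $\frac34$ the name of $T_\Phi$ is within $\operatorname{dist}$ $12\epsilon_0$ of some name of $T_{\Phi^0}$.

By (1), (a) and (b), on this set the simplified name is within norm distance $36\epsilon_0(1+W)+2$ of $\mathcal N$. On $A$ this is at most $\rho W/40$ for large $Q$, by (5). Thus $P(\mathcal Y_\Phi)\ge\frac12$.

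It follows from (9) that, for any ball of $\bar d$-radius $\epsilon_0$, the good tables with $\mathcal L_n(T_\Phi)$ in the ball have probability at most $e^{-KL/4}$. All good tables give elements of $\mathcal U$, and together they have probability at least $\frac12$. So at least $\frac12e^{KL/4}$ balls are needed.

Finally, $n/L$ is fixed, while $K\ge e^{c_2L}$ in the smooth algebra and $K\ge(c_2L)^D$ in the entire algebra, for large $Q$. The proposition follows. $\square$

## §5 Transformations without analytic covers

The following statement contains Theorems A and B. It applies in both the finite and the infinite case.

**Theorem 5.1.**

(i) *Take the smooth algebra, $D=1$, and any sequence $\mathbf A$. A residual set of $T\in\mathcal O$ have no cover of class $\mathbf A$, in any dimension.*

(ii) *Take the entire algebra and $D=d+1$. A residual set of $T\in\mathcal O$ have no analytic cover of dimension at most $d$.*

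*Proof.* In (ii), take $\mathbf A=(r!)$ and consider only types of dimension at most $d$. For each type $\mathfrak t$ under consideration, the set
$$\mathcal O_{\mathfrak t}:=\big\{T\in\mathcal O:\ \exists n,\ \ \bar d(\mathcal L_n(T),\mathfrak S_n(\mathfrak t))>\epsilon_0/3\big\}$$
is open.

Suppose that it misses a non-empty open set $\mathcal U$. Apply Proposition 2.1 with radius $\epsilon_0/3$. The laws $\mathcal L_n(T)$, $T\in\mathcal U$, are then covered by $\exp(e^{o(n)})$ balls of radius $\epsilon_0$ in case (i), and by $\exp(O(n^{d+1}))$ such balls in case (ii).

Proposition 4.1 requires $\exp(e^{cn})$ and $\exp(cn^{d+2})$ balls respectively, for infinitely many $n$. This is a contradiction, so $\mathcal O_{\mathfrak t}$ is dense.

There are countably many types, so $\bigcap_{\mathfrak t}\mathcal O_{\mathfrak t}$ is residual. By Proposition 2.2, no member of it has a cover of the stated kind. $\square$

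*Proof of Theorems A and B.* Intersect the residual sets of Theorem 5.1 with that of Proposition 3.1. For Theorem A take $\mathbf A=(e^{r^2})$, which excludes analytic and Gevrey covers together. The manifolds are $\mathbb T\times N$ and $\mathbb T\times N\times\mathbb{RP}^1$, of dimensions $D+4$ and $D+5$. $\square$

**Remarks.**

1) A cover of an extension of $T$ is a cover of $T$. Multiplying the finite measure examples by a hyperbolic toral automorphism therefore gives ergodic examples with positive entropy, in two more dimensions.

2) For the finite measure example of Theorem B, the least dimension of an analytic model lies between $d+1$ and $d+5$. Our count does not give an analogue of Theorem B for $C^\infty$ models, since the first bound of Proposition 2.1 has the same form in every dimension.

## §6 Entropy dimension

### The example

We recall the setting of [AP, §7].

- $R$ is an irrational rotation of the circle, and $f$ is a function whose sums $f_n:=\sum_{j<n}f\circ R^j$ satisfy the weak invariance principle.
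- $(Y,\mu,S_s)$ is the special flow over the fair $2$-shift, whose roof takes the value $\alpha_i$ on the symbol $i$. Here $0<\alpha_0<\alpha_1$ are rationally independent.
- $\bar Q(y)\in\{0,1\}$ is the symbol of the column containing $y$.
- $T(\omega,y):=(R\omega,S_{f(\omega)}y)$.

In [AP] a generator $\xi$ of finite entropy is constructed, which refines the partition by $\bar Q(y)$. Let $K(\xi,n,\epsilon)$ be the least number of Hamming balls of radius $\epsilon$, among $\xi$-names of length $n$, whose union has measure greater than $1-\epsilon$.

The upper and lower *entropy dimensions* are the limits as $\epsilon\to0$ of the upper and lower limits in $n$ of
$$\frac{\log\log K(\xi,n,\epsilon)}{\log n}.$$
By [AP, Proposition 7.2], the upper one is at most $\frac12$. We show that the lower one is at least $\frac12$, assuming only that $f_n/\sqrt n$ converges in distribution to a standard Gaussian.

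### Occupation of unit cells

Define
$$p_k(\omega):=\tfrac1n\#\{t<n:\lfloor f_t(\omega)\rfloor=k\},\qquad H_n(\omega):=\sum_kp_k\log\tfrac1{p_k}.$$

**Proposition 6.1.** $\displaystyle\liminf_{n\to\infty}\frac{E(H_n)}{\log n}\ge\frac12$.

*Proof.* Fix $\delta\in(0,\frac12)$ and a large integer $b$. Let $t$ be uniform on $\{0,\dots,n-1\}$ and independent of $\omega$. Put $C_i:=\lfloor f_t/b^i\rfloor$. Then
$$E(H_n)=H(C_0\mid\omega)\ge\sum_{i\ge1}H(C_{i-1}\mid C_i,\omega).$$

Consider $i$ with $\ell:=b^{2i}\le\delta n$. Cut $[0,n)$ into blocks of $\ell$ times and a shorter remainder. Conditioning also on the block containing $t$ can only decrease the entropy.

For $t$ in a complete block, let $\beta$ and $\beta'$ be the proportions of times in that block having the same value as $t$ of $C_{i-1}$ and of $C_i$, respectively. Then $\beta'\ge\beta$, and
$$H(C_{i-1}\mid C_i,\omega)\ge(1-\delta)\,E\log(\beta'/\beta).$$
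Here and below, $t$ is conditioned to lie in a complete block.

By stationarity and the central limit theorem, which holds uniformly over intervals,
$$E(\beta)\le\frac2\ell\sum_{j<\ell}P\big(|f_j|\le\sqrt\ell/b\big)\le\frac2\ell\sum_{1\le j<\ell}\frac{\sqrt\ell}{b\sqrt j}+o(1)\le\frac5b$$
for large $i$. So $P(\beta>a/b)\le5/a$ for every $a>0$.

By tightness, there is $a_1$ with $P(|f_j|>a_1\sqrt j)\le\delta$ for all $j$. The values within $a_1\sqrt\ell$ of the initial value of a block meet at most $2a_1+2$ cells of length $\sqrt\ell$. Hence
$$P(\beta'<1/a)\le\delta+\frac{2a_1+2}a.$$

Choose $a$, independently of $b$, so that $(2a_1+7)/a\le\delta$. For $b>a^2$ and large $i$,
$$E\log(\beta'/\beta)\ge(1-2\delta)\log(b/a^2).$$
There are $\frac{\log n}{2\log b}-O(1)$ admissible values of $i$. Sum over them, and let $n\to\infty$, then $b\to\infty$, and then $\delta\to0$. $\square$

### Proof of Theorem C

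¶1 Fix $\delta\in(0,\frac14)$. Call $k$ *light* if $p_k\le n^{-1/2+2\delta}$, and let $\Pi(\omega)$ be the sum of $p_k$ over the light $k$. Each non-zero $p_k$ is at least $1/n$, so
$$H_n\le(\tfrac12-2\delta+\Pi)\log n.$$
By Proposition 6.1, $E(\Pi)\ge\delta$ for large $n$. Thus $\Omega_n:=[\Pi\ge\delta/2]$ has measure at least $\delta/2$.

¶2 Let $\mathcal B_s$ be the $\sigma$-algebra on $Y$ generated by the symbols and entry times of the columns entered up to time $s$. The next entry time is $\mathcal B_s$-measurable and is at most $s+\alpha_1$. The subsequent symbols are fair coin tosses, independent of $\mathcal B_s$.

The roof distribution is non-arithmetic. By the renewal theorem, there are therefore $\kappa>0$ and an integer $\tau\ge2$ such that
$$\mu\big(\bar Q(S_ry)\ne i\mid\mathcal B_s\big)\ge\kappa\qquad(i=0,1,\ \ r\ge s+\tau-1).$$

¶3 Fix $\omega\in\Omega_n$ and $v\in\{0,1\}^n$. In some residue class mod $\tau$, the set $\mathcal K$ of light $k$ satisfies $\sum_{k\in\mathcal K}p_k\ge\delta/(2\tau)$. For $k\in\mathcal K$ put
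$$X_k(y):=\tfrac1n\#\{t<n:\ \lfloor f_t\rfloor=k,\ \ \bar Q(S_{f_t}y)\ne v_t\}.$$
Then $0\le X_k\le p_k$, and $X_k$ is $\mathcal B_{k+1}$-measurable. By ¶2,
$$E(X_k\mid\mathcal B_{k+1-\tau})\ge\kappa p_k.$$
The Azuma–Hoeffding inequality gives
$$\mu\Big(\sum_{k\in\mathcal K}X_k<\frac{\kappa\delta}{4\tau}\Big)\le\exp\Big(-\frac{\kappa^2\sum_{\mathcal K}p_k}{8\max_{\mathcal K}p_k}\Big)\le\exp(-c\,n^{1/2-2\delta}),$$
where $c=\kappa^2\delta/(16\tau)$.

¶4 Let $\epsilon<\kappa\delta/(4\tau)$. Since $\xi$ refines the partition by $\bar Q$, ¶3 shows that each Hamming ball of radius $\epsilon$ meets $\Omega_n\times Y$ in measure at most $\exp(-cn^{1/2-2\delta})$.

A set of measure greater than $1-\epsilon$ meets $\Omega_n\times Y$ in measure at least $\delta/4$. Hence, for all large $n$,
$$K(\xi,n,\epsilon)\ge\tfrac\delta4\exp(c\,n^{1/2-2\delta}).$$
The lower entropy dimension is thus at least $\frac12-2\delta$, and $\delta$ is arbitrary. $\square$
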